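\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Nn}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bb}{\mathfrak b}
\newcommand{\mm}{\mathfrak m}

\title[$\epsilon$-regularity and the threshold $p=3$]{Epsilon-regularity for $p$-harmonic maps at a free boundary on a closed manifold: the threshold $p=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $p$-harmonic maps on a domain in $\R^n$ with free boundary on a closed submanifold $\Nn\subset\R^N$. For a round sphere and $p\ge2$, Mazowiecka, Rodiac, and Schikorra proved that a small Morrey norm of the gradient implies $C^{1,\alpha}$-regularity up to the boundary.

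We prove this for every $\Nn$ when $1<p\le3$, and deduce partial regularity of stationary maps. The exponent $3$ is sharp. If $3<p<n$ and $\Nn$ is a simple closed plane curve or an ellipsoid which is not round, there are solutions with arbitrarily small Morrey norm that are discontinuous at every boundary point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Harmonic functions whose boundary values are free to move on a closed manifold have a well developed regularity theory. On a half-space their traces are the half-harmonic maps of Da Lio and Rivi\`ere \cite{DR}, and Scheven \cite{Sch} proved partial regularity of stationary solutions for an arbitrary supporting manifold. We study how much of this survives when the exponent $2$ is replaced by $p\in(1,\infty)$.

Throughout, $D\subset\R^n$, $n\ge2$, is a smooth bounded domain and $\Nn\subset\R^N$ is a smooth closed submanifold.

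\begin{definition}
A map $u\in W^{1,p}(D,\R^N)$ with trace in $\Nn$ is \emph{$p$-harmonic with free boundary on $\Nn$} if
\begin{equation}\label{eq}
\int_D|\nabla u|^{p-2}\nabla u\cdot\nabla\zeta=0
\end{equation}
for every $\zeta\in W^{1,p}(D,\R^N)$ whose trace lies in $T_u\Nn$ almost everywhere on $\partial D$.
\end{definition}

Such maps are $C^{1,\alpha}$ inside $D$. At the boundary, minimizers were treated by Duzaar and Gastel \cite{DG}. For critical points, the closest earlier result is that of Mazowiecka, Rodiac, and Schikorra \cite{MRS}. Set
\[
M(x_0,R):=\sup_{|y_0-x_0|<R}\ \sup_{\rho<R}\ \rho^{p-n}\int_{B(y_0,\rho)\cap D}|\nabla u|^p .
\]
They proved that if $\Nn$ is a round sphere and $p\ge2$, there is $\epsilon>0$ such that $M(x_0,R)<\epsilon$ implies $u\in C^{1,\alpha}(B(x_0,R/2)\cap\overline D)$. We call this implication \emph{$\epsilon$-regularity}. Estimates that are uniform as $p\searrow n$, again for spheres, are given in \cite{MMR}. Both works rely on the conservation laws of the sphere. Our first theorem needs no symmetry, and it also covers $p<2$.

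\begin{theorem}[$\epsilon$-regularity]\label{th:main}
Let $1<p\le3$. There are $\epsilon,\alpha,C>0$, depending only on $p$, $D$, and $\Nn$, with the following property. If $u$ is $p$-harmonic with free boundary on $\Nn$ and $M(x_0,R)<\epsilon$ for some $x_0\in\overline D$ and $0<R\le\operatorname{diam}D$, then $u$ is $C^{1,\alpha}$ on $B(x_0,R/2)\cap\overline D$, and on this set
\[
R\,\|\nabla u\|_{L^\infty}+R^{1+\alpha}[\nabla u]_{C^\alpha}\le C\,M(x_0,R)^{1/p}.
\]
\end{theorem}

One might expect the same for all $p$. This is false.

\begin{theorem}[failure of $\epsilon$-regularity]\label{th:counter}
Let $3<p<n$, and let $\Nn\subset\R^2$ be a smooth simple closed curve which is not a circle. For every $D$ and every $\epsilon>0$ there is a bounded $p$-harmonic map $u$ with free boundary on $\Nn$ such that
\[
\sup_{y\in\R^n,\ \rho>0}\rho^{p-n}\int_{B(y,\rho)\cap D}|\nabla u|^p<\epsilon
\]
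and $u$ has no limit at any point of $\partial D$.
\end{theorem}

Together the two theorems settle the whole supercritical range. They also show that the roundness assumption of \cite{MRS} cannot be dropped.

\begin{corollary}\label{cor}
Let $1<p<n$.
\begin{enumerate}
\item $\epsilon$-regularity holds for all closed submanifolds if and only if $p\le3$.
\item Let $p>3$, and let $\Nn$ be a simple closed plane curve or an ellipsoid in $\R^N$. Then $\epsilon$-regularity holds for $\Nn$ if and only if $\Nn$ is round.
\end{enumerate}
\end{corollary}

For stationary maps, defined in \eqref{stat}, Theorem~\ref{th:main} has the usual consequence.

\begin{theorem}[partial regularity]\label{th:partial}
Let $1<p\le\min\{3,n\}$, and let $u$ be a stationary $p$-harmonic map with free boundary on $\Nn$. Then $u$ is locally $C^{1,\alpha}$ on $\overline D\setminus\Sigma$, where $\Sigma\subset\partial D$ is closed and $\mathcal H^{n-p}(\Sigma)=0$.
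\end{theorem}

We do not treat the conformal case $p=n\ge4$. Nor do we decide whether stationarity restores $\epsilon$-regularity for $p>3$. Discontinuous solutions of $n$-Laplace systems with antisymmetric potentials were recently found in \cite{MS,Schl}. There the potential is constructed along with the solution, whereas the equation in Theorem~\ref{th:counter} is fixed.

Let us explain where the exponent $3$ comes from. A solution that oscillates by $G$ at unit scale carries a tangential flux of order $G^{p-1}$. On a sphere this flux is conserved. For general $\Nn$ and $2<p\le3$ we show that conservation fails by at most $G^2$ times a power of the energy, which is negligible because $G^2\le G^{p-1}$. The tools are a weighted and penalized version of H\'elein's Coulomb frame \cite{Hel}, and a Hardy inequality with the degenerate weight $|\nabla u|^{p-2}$. Div-curl terms are handled by integrating in the normal direction, in the spirit of \cite{LS}. The use of a small power weight in the test function is inspired by Iwaniec and Sbordone \cite{IS}.

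Conversely, where the curvature of a curve varies, a fraction of order $G^3$ of the flux can be destroyed at an energy cost of order $G^p$. Destroying all of it costs $G^{p-3}$, which is small if $p>3$. We realize this by repeatedly replacing a boundary force with many concentrated ones. The scaling is that of Cioranescu and Murat \cite{CM}. Producing everywhere discontinuous solutions by successive insertions goes back to Rivi\`ere \cite{Riv}, although no topology is involved here.

Section~\ref{s:growth} contains the growth estimates, and Sections~\ref{s:eps} and~\ref{s:partial} prove Theorems~\ref{th:main} and~\ref{th:partial}. The building block of the counterexample is constructed in Section~\ref{s:block} and iterated in Section~\ref{s:counter}.

\medskip
\noindent\textbf{Notation.} The constants $c$, $C$, and those in $\lesssim$ depend only on $p$, $D$, $\Nn$. We write $p'=p/(p-1)$, $\delta(y)=\dist(y,\partial D)$, and $y^*$ for a point of $\partial D$ nearest to $y$. For $x\in\partial D$ we use the flattening chart $\Psi_x(y)=x+O_x(y',y_n+f_x(y'))$. Here $O_x$ is orthogonal, $f_x(0)=0$, $\nabla f_x(0)=0$, and $\{y_n>0\}$ corresponds to $D$.

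We use three standard facts. First, let $V(\xi)=|\xi|^{(p-2)/2}\xi$. There is $\alpha_0\in(0,1)$ such that every $p$-harmonic $v\colon B_r\to\R^N$ satisfies
\begin{equation}\label{int}
\sup_{B_{r/2}}|\nabla v|^p+r^{2\alpha_0}[V(\nabla v)]^2_{C^{\alpha_0}(B_{r/2})}\lesssim\fint_{B_r}|\nabla v|^p,
\end{equation}
see \cite{Uhl,Tol,DSV}. Second, \eqref{int} also holds on a half-ball if $v$ has free boundary on an affine subspace along the flat face. Indeed, reflecting the tangential components evenly and the normal components oddly gives a $p$-harmonic map. Third, for $1<q<\infty$ we have Hardy's inequalities on $(0,\infty)$,
\begin{equation}\label{hardy}
\Big\|t^{-b}\int_t^\infty s^{b-1}k(s)\,ds\Big\|_q\le\frac{\|k\|_q}{1/q-b},\qquad
\Big\|t^{b-1}\int_0^t s^{-b}k(s)\,ds\Big\|_q\le\frac{\|k\|_q}{1/q'-b},
\end{equation}
whenever the denominator is positive.

\section{The growth estimates}\label{s:growth}

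Let $1<p\le3$ and $Z_\rho=(-\rho,\rho)^{n-1}\times(0,\rho)$. For $x_1\in\partial D$ and small $r$, we pull a solution back to $Z_4$ by $\Psi_{x_1}(r\,\cdot)$ and call it $u$ again. Norms, products, and integrals refer to the pulled-back metric divided by $r^2$, which is $I+O(r)$. A function is \emph{supported in $Z_\rho$} if it vanishes outside $Z_\rho$ and near the top and lateral faces. It need not vanish on $\{x_n=0\}$. We assume
\begin{equation}\label{small}
\|\nabla u\|_{L^p(Z_4)}\le\eps,\qquad 0<G:=\sup_{Z_4}\big(x_n|\nabla u|+\dist(u,\Nn)\big)\le\eps .
\end{equation}
The difficulty is that $G$ may be much smaller than $\|\nabla u\|_p$.

Let $\pi$ be the nearest point projection onto $\Nn$, and let $\Pi(z)$ be the orthogonal projection onto $T_{\pi(z)}\Nn$. We abbreviate
\[
\Pi=\Pi(u),\quad \Pi^\perp=I-\Pi,\quad d=u-\pi(u),\quad a=|\nabla u|^{p-2},\quad A=a\nabla u .
\]
Then $|d|\le G$, and $d=0$ on $\{x_n=0\}$. Moreover $\Pi^\perp\nabla u=\Pi^\perp\nabla d$ and $\Pi\nabla d=-(\nabla\Pi)d$. Hence
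\begin{equation}\label{alg}
d\cdot\nabla u=d\cdot\nabla d,\qquad
\nabla u\cdot\nabla d=|\Pi^\perp\nabla u|^2+O(|d||\nabla u|^2)=|\nabla d|^2+O(|d||\nabla u|^2).
\end{equation}
Let $m$ be the rank of $\Pi$. A \emph{frame} is a map $Q\in W^{1,p}(Z_3,\R^{N\times m})$ with $Q^TQ=I$ and $QQ^T=\Pi$. Its connection form $\Omega=Q^T\nabla Q$ is antisymmetric, and
\begin{equation}\label{dQ}
\nabla Q=Q\Omega+(\nabla\Pi)Q .
\end{equation}

\begin{proposition}[Growth estimates]\label{pr:growth}
If \eqref{small} holds with $\eps$ small enough, there is a frame $Q$ with $\|\nabla Q\|_p\lesssim\eps$ such that
\begin{equation}\label{flux}
\Big|\int Q^TA\cdot\nabla\varphi\Big|\lesssim\eps\,G^{p-1}\big(\|\varphi\|_\infty+\|\nabla\varphi\|_p\big)+G\int|A||\nabla\varphi|
\end{equation}
for all bounded $\varphi\in W^{1,p}(Z_3,\R^m)$ supported in $Z_2$. Moreover,
\begin{equation}\label{cacc}
\int_{Z_1}x_n^{\eps}\big(|\nabla u|^p+x_n^{-p}|d|^p\big)\lesssim G^p .
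\end{equation}
\end{proposition}

All our test functions come from the next lemma. Integrals in $dt$ are taken along vertical lines.

\begin{lemma}\label{la:prim}
Let $\psi\in W^{1,p}_{loc}$ and $f\in C^1$ on $Z_3$, and let one of them be supported in $Z_2$. Then $\chi=-\int_{x_n}^2\psi\,\partial_nf\,dt$ satisfies
\[
|\nabla\chi-\psi\nabla f|\lesssim\int_{x_n}^2|\nabla\psi||\nabla f|\,dt .
\]
If $\psi\in C_c^\infty(Z_4)$ and $f\in C^1(Z_4)$, then $\chi=\int_0^{x_n}\psi\,\partial_nf\,dt$ satisfies the same bound with $\int_0^{x_n}$ on the right.
\end{lemma}

\begin{proof}
In the first case $\partial_n\chi=\psi\,\partial_nf$. For $j<n$, integration by parts in $t$ gives
\[
\partial_j\chi=\psi\,\partial_jf+\int_{x_n}^2(\partial_n\psi\,\partial_jf-\partial_j\psi\,\partial_nf)\,dt .
\]
This holds for smooth functions, and in general by mollification. The second case is the same.
\end{proof}

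\begin{lemma}\label{la:frame}
There is a frame with $\|\Omega\|_p\lesssim G\eps$. If $p>2$, there is also a frame for which $Y:=(a+G^2|\Omega|^{p-2})\Omega$ satisfies
\begin{equation}\label{coulomb}
\|\Omega\|_p\lesssim\eps,\qquad\int a|\Omega|^2\lesssim G^2\eps^p,\qquad\|Y\|_{p'}\lesssim G\eps^{p-1},\qquad\int_{Z_3}Y^{ij}\cdot\nabla\chi=0
\end{equation}
for all $i,j$ and all $\chi\in W^{1,p}(Z_3)$.
\end{lemma}

\begin{proof}
Suppose first that $u$ is smooth in $Z_4$. The curvature of the connection $\Pi\nabla$ is $[\partial_i\Pi,\partial_j\Pi]=O(|\nabla u|^2)$. Take an orthonormal basis of the range of $\Pi$ at $3e_n$. Transport it in parallel along rays in the top face of $Z_3$, and then vertically downwards. In this gauge $\Omega$ is an integral of the curvature along those lines. Since $|\nabla u|\le G/x_n$,
\[
|\Omega|\lesssim G^2+\int_{x_n}^3|\nabla u|^2\,dt\lesssim G^2+G\int_{x_n}^3|\nabla u|\,\frac{dt}t .
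\]
For $u\in C^1(Z_4)$, mollification on compact subsets and the Arzel\`a--Ascoli theorem give a locally Lipschitz frame with the same bound. Now \eqref{hardy} yields $\|\Omega\|_p\lesssim G\eps$.

For $p>2$, minimize
\[
\int_{Z_3}\tfrac12a|\Omega|^2+\tfrac1pG^2|\Omega|^p
\]
among all frames. By \eqref{dQ}, the direct method gives a minimizer. Comparison with the first frame shows that the minimum is $\lesssim G^2\eps^p$. This gives the first two bounds, and then
\[
\|Y\|_{p'}\le\|\nabla u\|_p^{(p-2)/2}\|a^{1/2}\Omega\|_2+G^2\|\Omega\|_p^{p-1}\lesssim G\eps^{p-1}.
\]
Vary $Q$ to $Qe^{tS}$ with $S\in C^\infty(\overline{Z_3},\mathfrak{so}(m))$. The variation of $\Omega$ is $\nabla S+[\Omega,S]$, and $\Omega\cdot[\Omega,S]=0$. So $\int Y\cdot\nabla S=0$, and the last claim follows by density.
\end{proof}

The trivial bound for $\int|d||\nabla u|^p$ is linear in $G$. We need a quadratic one.

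\begin{lemma}\label{la:normal}
If $2<p\le3$, then $\int_{Z_2}|d||\nabla u|^p\lesssim G^2\eps$.
\end{lemma}

\begin{proof}
We first show that all $0\le h\in W^{1,p}_0(Z_3)$ satisfy
\begin{equation}\label{whardy}
\int h|\nabla u|^p\lesssim G\eps^{p/2}\Big(\int a|\nabla h|^2\Big)^{1/2}+G^{p-1}\int h|\nabla u| .
\end{equation}
By approximation and Fatou's lemma we may take $h\in C_c^\infty(Z_3)$. Let $\vartheta(x_n)$ be a cutoff which is $1$ for $x_n\le3$ and $0$ near $x_n=4$. We test the equation with $\vartheta\int_0^{x_n}h\,\partial_nu\,dt$, which has compact support in $Z_4$. Lemma~\ref{la:prim} and $|\nabla u|\le G/x_n$ give
\[
\int h|\nabla u|^p\lesssim G\int|\nabla u|^{p-2}\Big(\frac1{x_n}\int_0^{x_n}|\nabla h||\nabla u|\,dt\Big)+G^{p-1}\int h|\nabla u| .
\]
By H\"older's inequality and \eqref{hardy} with $q=p/2>1$, the first term is at most a constant times
\[
G\eps^{p-2}\big\||\nabla h||\nabla u|\big\|_{p/2}\le G\eps^{p-2}\|a^{1/2}\nabla h\|_2\,\|\nabla u\|_p^{(4-p)/2}.
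\]
This proves \eqref{whardy}.

Let $\eta$ be a cutoff supported in $Z_3$ with $\eta=1$ on $Z_2$. Put $I_1=\int\eta^2|d||\nabla u|^p$ and $I_2=\int\eta^2a|\nabla d|^2$. Testing the equation with $\eta^2d$ and using \eqref{alg}, we find $I_2\lesssim I_1+GI_2^{1/2}$. Thus $I_2\lesssim I_1+G^2$. Now \eqref{whardy} with $h=\eta^2|d|$ gives
\[
I_1\lesssim G\eps^{p/2}\big(I_1^{1/2}+G\big)+G^p\eps ,
\]
and so $I_1\lesssim G^2\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:growth}]
We use the first frame of Lemma~\ref{la:frame} if $p\le2$, and the second if $p>2$. In both cases $\|\nabla Q\|_p\lesssim\eps$. The map $Q\varphi$ is an admissible test function, so
\[
-\int Q^TA\cdot\nabla\varphi=\int A\cdot Q\Omega\varphi+\int A\cdot(\nabla\Pi)Q\varphi=:\mathrm I+\mathrm{II}.
\]
The vectors $(\partial_j\Pi)Q\varphi$ are normal, so in $\mathrm{II}$ we may replace $A$ by $a\nabla d$. With $S^{kl}=(\partial_{z_l}\Pi^{kj})(u)(Q\varphi)^j$ this gives $\mathrm{II}=\int A^l\cdot\nabla d^k\,S^{kl}$. The map $(d^kS^{kl})_l$ has zero trace. Testing the equation with it, we obtain
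\begin{equation}\label{II}
|\mathrm{II}|=\Big|\int A^l\cdot\nabla S^{kl}\,d^k\Big|\lesssim\|\varphi\|_\infty\int_{Z_2}|d||A|\big(|\nabla u|+|\Omega|\big)+G\int|A||\nabla\varphi| .
\end{equation}

If $p\le2$, then $\mathrm I$ and the first term on the right of \eqref{II} are $\lesssim G\eps^p\|\varphi\|_\infty$. Since $G\le G^{p-1}$, we get \eqref{flux}.

Let $2<p\le3$. By Lemma~\ref{la:normal}, and since $\int|A||\Omega|\le\eps^{p/2}\|a^{1/2}\Omega\|_2\lesssim G\eps^p$, the first term on the right of \eqref{II} is $\lesssim G^2\eps\|\varphi\|_\infty$. Next,
\[
\mathrm I=\int Y^{ij}\cdot Q^{ki}\varphi^j\nabla u^k+O\big(G^2\eps^p\|\varphi\|_\infty\big).
\]
By Lemma~\ref{la:prim}, the bound $|\nabla u|\le G/x_n$, and \eqref{hardy}, the field $Q^{ki}\varphi^j\nabla u^k$ differs from a gradient by a field of $L^p$-norm $\lesssim G(\eps\|\varphi\|_\infty+\|\nabla\varphi\|_p)$. So \eqref{coulomb} gives $|\mathrm I|\lesssim G^2\eps(\|\varphi\|_\infty+\|\nabla\varphi\|_p)$. As $p\le3$, we have $G^2\le G^{p-1}$, and \eqref{flux} follows.

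We turn to \eqref{cacc}. Let $\eta=\eta_1(x')\eta_2(x_n)$ be a cutoff supported in $Z_2$, with $\eta=1$ on $Z_1$ and $\eta_2$ nonincreasing. Let $q=\pi(u(e_n))$, so that $|u-q|\lesssim G(1+|\log x_n|)$. Set
\[
X=\|x_n^{\eps/p}\eta\nabla u\|_p,\qquad f=\eta^p(u-q),\qquad\varphi=-\int_{x_n}^2t^\eps Q^T\partial_nf\,dt .
\]
Since $x_n|\nabla f|\lesssim G\eta^{p-1}$, we have $\|\varphi\|_\infty\lesssim G/\eps$. Lemma~\ref{la:prim} and the monotonicity of $\eta_2$ give
\[
|\nabla\varphi-x_n^\eps Q^T\nabla f|\lesssim\eta^{p-1}\int_{x_n}^2t^{\eps-1}\big(\eps\eta|\nabla u|+\eps|u-q|+G|\nabla Q|\big)\,dt .
\]
By \eqref{hardy} with $b=\eps/p'$, it follows that
\[
\nabla\varphi=x_n^\eps\eta^pQ^T\nabla u+x_n^{\eps/p'}\eta^{p-1}\mathcal R,\qquad\|\mathcal R\|_p\lesssim\eps X+G .
\]
In particular $\|\nabla\varphi\|_p\lesssim X+G$ and $\int|A||\nabla\varphi|\lesssim X^{p-1}(X+G)$. Inserting $\varphi$ into \eqref{flux} and using $G\le\eps$, we get
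\begin{equation}\label{tang}
\int x_n^\eps\eta^pa|\Pi\nabla u|^2\lesssim\eps X^p+GX^{p-1}+G^{p-1}X+G^p .
\end{equation}

For the normal part, the second inequality in \eqref{hardy} gives
\begin{equation}\label{dh}
\|x_n^{\eps/p-1}\eta d\|_p\lesssim X+G .
\end{equation}
Test the equation with $x_n^\eps\eta^pd$. By \eqref{alg} and \eqref{dh},
\[
\int x_n^\eps\eta^pa|\Pi^\perp\nabla u|^2\lesssim GX^p+\eps X^{p-1}(X+G)+GX^{p-1}.
\]
We add this to \eqref{tang}. For small $\eps$, Young's inequality yields $X\lesssim G$. Together with \eqref{dh} this is \eqref{cacc}.
\end{proof}

\section{$\epsilon$-regularity: Proof of Theorem~\ref{th:main}}\label{s:eps}

\begin{proposition}\label{pr:decay}
There is $C_0$ such that for every $\theta\in(0,\frac14)$ there is $\eps>0$ with the following property. If $r\le\eps$ and \eqref{small} holds, then
\[
\theta|\nabla u(\theta e_n)|+\dist(u(\theta e_n),\Nn)\le C_0\theta G .
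\]
\end{proposition}

\begin{proof}
Take any sequence $u_k$ satisfying \eqref{small} with $r_k\le\eps_k\to0$. Put $q_k=\pi(u_k(e_n))$ and $v_k=(u_k-q_k)/G_k$. By \eqref{int}, along a subsequence $q_k\to q$ and $v_k\to v$ in $C^1_{loc}(Z_4)$, where $v$ is $p$-harmonic. Also $d_k/G_k\to\Pi^\perp(q)v$ locally uniformly. By \eqref{cacc} and Fatou's lemma,
\[
\int_{Z_1}|\nabla v|^p+x_n^{-p}|\Pi^\perp(q)v|^p\le C .
\]
So $v\in W^{1,p}(Z_1)$, and its trace on $\{x_n=0\}$ lies in $T_q\Nn$.

By \eqref{cacc} and H\"older's inequality, the functions $|\nabla v_k|^{p-1}$ are equi-integrable on $Z_1$. Along a subsequence, the frames $Q_k$ converge a.e.\ to a constant orthonormal basis $Q$ of $T_q\Nn$. Dividing \eqref{flux} by $G_k^{p-1}$ and passing to the limit, we get
\[
\int|\nabla v|^{p-2}\nabla v\cdot\nabla(Q\varphi)=0
\]
for all smooth $\varphi$ supported in $Z_1$. Thus $v$ has free boundary on $T_q\Nn$. By reflection, $|\nabla v|\le C_1$ on $B^+(0,\frac12)$, with $C_1$ independent of the sequence. Hence $\theta|\nabla v(\theta e_n)|+|\Pi^\perp(q)v(\theta e_n)|\le2C_1\theta$. The claim follows by contradiction, with $C_0=2C_1+1$.
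\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Write $M=M(x_0,R)$. Put $\gamma=\frac12\min\{1,p-1\}$ and $s=\gamma/(n+2\alpha_0)$. Fix $\beta\in(\frac12,1)$ with $(1-\beta)p\le\alpha_0s$.

\emph{Step 1: H\"older continuity.} Let $b=\delta|\nabla u|+\dist(u,\Nn)$. If $y\in B(x_0,3R/4)\cap D$ and $\delta(y)\le cR$, then $b(y)\lesssim M^{1/p}$. This follows from \eqref{int} and from Poincar\'e's inequality on $B(y^*,2\delta(y))$ for $\dist(u,\Nn)$, extended by zero outside $D$.

For $x_1\in\partial D\cap B(x_0,2R/3)$ let $b^*(\rho)=\sup_{B(x_1,\rho)\cap D}b$. Given $y\in B(x_1,\rho)\cap D$, apply Proposition~\ref{pr:decay} in the chart at $y^*$ with $r=\delta(y)/\theta$. The case $G=0$ is trivial. If $M$ and $\rho/R$ are small, depending on $\theta$, we obtain
\[
b^*(\rho)\le C_2\theta\,b^*(C_2\rho/\theta),
\]
with $C_2\ge1$ independent of $\theta$. Fix $\theta$ with $C_2\theta\le(\theta/C_2)^\beta$. Iteration gives $b^*(\rho)\lesssim(\rho/R)^\beta M^{1/p}$.

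Now rescale so that $R=1$. Since $R\le\operatorname{diam}D$, the charts remain uniformly smooth. Using \eqref{int} away from $\partial D$, we have $|\nabla u|\lesssim M^{1/p}(1+\delta^{\beta-1})$ on $B(x_0,\frac35)\cap D$. As $(1-\beta)p<1$, for $y\in B(x_0,\frac{11}{20})\cap\overline D$ and $r\le c$ we get
\begin{equation}\label{morrey}
\operatorname*{osc}_{B(y,r)\cap D}u\lesssim r^\beta,\qquad\fint_{B(y,r)\cap D}|\nabla u|^p\lesssim Mr^{-(1-\beta)p}.
\end{equation}

\emph{Step 2: comparison.} Consider a half-ball $B_r^+$ in the chart at a boundary point, with the Euclidean metric. This changes the equation by a relative error $O(r)$. Let $q=u(0)\in\Nn$ and
\[
\hat u=u-\Pi^\perp(q)(\pi(u)-q).
\]
Then $\hat u-q\in T_q\Nn$ on the flat face, and $|\nabla\hat u-\nabla u|\lesssim r^\beta|\nabla u|$. Let $v$ minimize the $p$-energy on $B_r^+$ subject to $v=\hat u$ on the curved face and $v-q\in T_q\Nn$ on the flat face. Radial retraction onto a ball centered at $q$ shows that $|v-q|\lesssim r^\beta$.

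Put $\zeta=\hat u-v$. The map $\zeta-\Pi^\perp(u)\Pi(q)\zeta$ is admissible in \eqref{eq}, and its gradient differs from $\nabla\zeta$ by at most $Cr^\beta(|\nabla\zeta|+|\nabla u|)$. Using also the equation for $v$, we find
\[
\int_{B_r^+}\big(|\nabla\hat u|^{p-2}\nabla\hat u-|\nabla v|^{p-2}\nabla v\big)\cdot\nabla\zeta\lesssim r^\gamma\int_{B_r^+}|\nabla u|^p .
\]
The integrand on the left is comparable to $|V(\nabla\hat u)-V(\nabla v)|^2$. Therefore
\begin{equation}\label{comp}
\int_{B_r^+}|V(\nabla u)-V(\nabla v)|^2\lesssim r^\gamma\int_{B_r^+}|\nabla u|^p .
\end{equation}

\emph{Step 3: the gradient.} Let $y\in B(x_0,\frac12)\cap\overline D$, let $r$ be small, and put $\rho=r^{1+s}$. If $\delta(y)\ge r/8$, apply \eqref{int} to $u$ on $B(y,r/8)$. Otherwise use \eqref{comp} at $y^*$ and apply \eqref{int} to $v$. In both cases \eqref{morrey} gives
\[
\inf_{\xi}\fint_{B(y,\rho)\cap D}|V(\nabla u)-\xi|^2\lesssim Mr^{-(1-\beta)p}\big(r^{2\alpha_0s}+r^{\gamma-ns}\big)\lesssim M\rho^{\alpha_0s/(1+s)} .
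\]
By Campanato's theorem, $V(\nabla u)$ has a H\"older norm $\lesssim M^{1/2}$. Since $V^{-1}$ is homogeneous of degree $2/p$ and locally H\"older continuous, the theorem follows.
\end{proof}

\section{Partial regularity: Proof of Theorem~\ref{th:partial}}\label{s:partial}

A solution of \eqref{eq} is \emph{stationary} if
\begin{equation}\label{stat}
\int_D|\nabla u|^{p-2}\big(|\nabla u|^2\delta_{ij}-p\,\partial_iu\cdot\partial_ju\big)\partial_i\xi^j=0
\end{equation}
for all $\xi\in C^\infty(\overline D,\R^n)$ tangent to $\partial D$. The following argument is standard, compare \cite{Sch,MRS}.

\begin{proof}[Proof of Theorem~\ref{th:partial}]
For $x\in\partial D$ let $e(r)=\int_{\Psi_x(B_r^+)}|\nabla u|^p$. In \eqref{stat} take the push-forward by $\Psi_x$ of $\psi(|y|)y$, where $\psi$ is nonincreasing and approximates the indicator function of $[0,r]$. This gives $(n-p-Cr)e(r)\le(1+Cr)re'(r)$ for a.e.\ small $r$. So $\exp(Cr)r^{p-n}e(r)$ is nondecreasing.

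By \cite[Corollary 3.2.3]{Zie}, $r^{p-n}\int_{B(x_0,r)\cap D}|\nabla u|^p\to0$ for all $x_0$ outside an $\mathcal H^{n-p}$-null set. Let $x_0\in\partial D$ be such a point. By monotonicity, the normalized energy is as small as we wish on all small balls centered on $\partial D$ near $x_0$. A ball $B(y,\rho)$ with $\rho\ge\delta(y)/2$ lies in $B(y^*,3\rho)$, and \eqref{int} reduces smaller balls to this case. Hence $M(x_0,R)<\epsilon$ for some $R$, and Theorem~\ref{th:main} applies. We take for $\Sigma$ the set of points near which $u$ is not $C^{1,\alpha}$.
\end{proof}

\section{A building block for $p>3$}\label{s:block}

From now on $3<p<n$, and $\Nn\subset\R^2$ is as in Theorem~\ref{th:counter}. Let $\gamma\colon\R\to\Nn$ be a periodic arclength parametrization. Write $\tau=\gamma'$, $\tau'=\kappa\nu$, and $\nu'=-\kappa\tau$. For $\mathcal O=D$ or $\mathcal O=\R^n_+$, let $\mathcal A(\mathcal O)$ be the set of pairs $U=(\varphi,d)$ of scalar functions with
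\[
\nabla U\in L^p(\mathcal O),\qquad d=0\text{ on }\partial\mathcal O,\qquad|d|\le t_0 .
\]
The small number $t_0$ is fixed in Lemma~\ref{la:reg}. We put
\[
u=\Gamma(U):=\gamma(\varphi)+d\,\nu(\varphi),\qquad J=1-\kappa(\varphi)d,\qquad E(U)=\frac1p\int_{\mathcal O}|\nabla u|^p,
\]
and keep the notation $a$, $A$. Since $\nabla u=J\tau\nabla\varphi+\nu\nabla d$, we have $|\nabla u|=(1+O(t_0))|\nabla U|$. Let $\dot H=\{\zeta\in L^{np/(n-p)}(\R^n_+):\nabla\zeta\in L^p\}$.

A measure $\omega\ge0$ on $\partial\mathcal O$ is \emph{subcritical} if $\omega(B(x,r))\le Lr^{n-p+\alpha}$ for all balls and some $L,\alpha>0$. For such $\omega$, Adams' trace inequality \cite{Ada} states that
\begin{equation}\label{adams}
\|\zeta\|_{L^q(\omega)}\le C_\alpha L^{1/q}\|\nabla\zeta\|_{L^p(\R^n)},\qquad q=p\,\frac{n-p+\alpha}{n-p},\quad\zeta\in C_c^\infty(\R^n).
\end{equation}
By density and extension, Sobolev functions are defined $\omega$-a.e. For $x\in\partial\mathcal O$ and small $r$, the inequalities of H\"older and Poincar\'e then give
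\begin{equation}\label{adams2}
\int_{B(x,r)}|\zeta-\bar\zeta|^p\,d\omega\le C_\alpha Lr^\alpha\int_{B(x,2r)\cap\mathcal O}|\nabla\zeta|^p .
\end{equation}
Here $\bar\zeta$ is the mean over $B(x,r')\cap\mathcal O$ for any $r'\le r$ comparable to $r$. If $\zeta$ vanishes outside $B(x,r)$, we may take $\bar\zeta=0$. Finally, set
\[
\Theta_U(r)=\sup_{x\in\partial\mathcal O}r^{p-n}\int_{B(x,r)\cap\mathcal O}|\nabla U|^p,\qquad
N_\omega(r)=\sup_{x\in\partial\mathcal O}\ \sup_\zeta\ r^{p-n}\Big(\int|\zeta|\,d\omega\Big)^{p'},
\]
where $\zeta$ vanishes outside $B(x,r)$ and $\|\nabla\zeta\|_p\le1$. By \eqref{adams2}, $N_\omega(r)\le C_\alpha(Lr^\alpha)^{p'}$.

We shall measure tangential forces with weights. Given periodic functions $b_\pm>0$ and an $\R^2$-valued measure $\mu$, define the measure
\[
\bb(\varphi,\mu)=b_+(\varphi)\big(\tau(\varphi)\cdot\mu\big)^++b_-(\varphi)\big(\tau(\varphi)\cdot\mu\big)^- .
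\]
It is subadditive in $\mu$. Put $\alpha_1=1/(2p')$.

\begin{proposition}[Building block]\label{pr:block}
There are $c_1>0$ and a compact set $\mathcal K\subset\R^n_+$ such that, for every small $\eps>0$, there are smooth $b_\pm\colon\R\to[\frac12,2]$, with the period of $\gamma$, for which the following holds. For each $\theta\in\R$ and each sign $s$ there are $g\in\{\eps,\eps^3\}$, a continuous $W=(\psi,d)\in\dot H\cap\mathcal A(\R^n_+)$, and an $\R^2$-valued measure $\mu$ on $\partial\R^n_+$ such that $w=\Gamma(\theta+\psi,d)$ and $F=\mu(\partial\R^n_+)$ satisfy
\begin{gather}
\int|\nabla w|^{p-2}\nabla w\cdot\nabla\zeta=\int\zeta\cdot d\mu\qquad\text{for all }\zeta\in\dot H,\label{b1}\\
|W|+\|\nabla W\|_p\lesssim g,\qquad\int_{\mathcal K}|\nabla w|^p\gtrsim g^p,\qquad|\mu|(B(x,r))\lesssim g^{p-1}\min\{r^{n-p+\alpha_1},1\},\label{b2}\\
s\,\tau(\theta)\cdot F\approx g^{p-1},\qquad\bb(\theta+\psi,\mu)(\partial\R^n_+)+2c_1\eps^2\int|\nabla w|^p\le b_s(\theta)\,|\tau(\theta)\cdot F| .\label{b3}
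\end{gather}
\end{proposition}

Seen from far away, the block exerts the force $F$ at the point $\gamma(\theta)$. By \eqref{b3}, its actual weighted tangential force is smaller, and the gain controls its energy. The proof uses two lemmas.

\begin{lemma}\label{la:reg}
There are $t_0,r_0>0$ such that the following holds. Let $\omega$ be subcritical. Let $U\in\mathcal A(\mathcal O)$ satisfy $E(U)\le E(\hat U)+\int|\varphi-\hat\varphi|\,d\omega$ for all $\hat U\in\mathcal A(\mathcal O)$ equal to $U$ outside a bounded set. Then:
\begin{enumerate}
\item $\Theta_U(r)\lesssim\Theta_U(r_1)+\sup_{\rho\le r_1}N_\omega(\rho)$ for $r\le r_1\le r_0$.
\item $\|d\|_\infty^p\lesssim\sup_{r>0}\Theta_U(r)$.
\item If $0<\alpha<1$, $\|\nabla U\|_p^p\le L$, and $N_\omega(r)\le Lr^\alpha$ for $r\le r_0$, then $\Theta_U(r)\le C_\alpha Lr^\alpha$ for all $r$, and $[U]^p_{C^{\alpha/p}(\overline{\mathcal O})}\le C_\alpha L$.
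\end{enumerate}
\end{lemma}

\begin{proof}
In the chart at $x\in\partial\mathcal O$, let $\hat U$ minimize $\int_{B^+_{r/2}}|\nabla\hat U|^p$ with $\hat U=U$ on the curved face and $\hat d=0$ on the flat face. Truncation shows that $|\hat d|\le t_0$. By uniform convexity and the hypothesis, with integrals over $B_{r/2}^+$,
\begin{align*}
\int|\nabla(U-\hat U)|^p&\lesssim\int|\nabla U|^p-\int|\nabla\hat U|^p\\
&\lesssim(t_0+r)\int|\nabla U|^p+\big(r^{n-p}N_\omega(r)\big)^{1/p'}\|\nabla(U-\hat U)\|_p .
\end{align*}
By reflection, \eqref{int} applies to $\hat U$. So for small $\theta_0$,
\[
\Theta_U(\theta_0r)\lesssim\big(\theta_0^p+(t_0+r_0)\theta_0^{p-n}\big)\Theta_U(r)+\theta_0^{p-n}N_\omega(r).
\]
Choose $\theta_0$, and then $t_0$ and $r_0$, so that $\Theta_U(\theta_0r)\le\theta_0\Theta_U(r)+CN_\omega(r)$. Iteration gives (1) and the first part of (3).

The same comparison on interior balls, where $\omega$ plays no role, gives
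\[
\rho^{p-n}\int_{B(y,\rho)}|\nabla U|^p\lesssim\frac\rho t\,\Theta_U(2t)\qquad\text{for }\rho\le t:=\dist(y,\partial\mathcal O).
\]
Morrey's lemma now completes (3). It also bounds the oscillation of $d$ on $B(y,t/2)$ by $C\Theta_U(2t)^{1/p}$. Poincar\'e's inequality for $d$, extended by zero, bounds its mean there by the same quantity. This proves (2).
\end{proof}

The next lemma is a form of Kato's inequality up to the boundary, compare \cite{BP}.

\begin{lemma}\label{la:kato}
Let $U\in\mathcal A(\mathcal O)$ be continuous on $\overline{\mathcal O}$, with $\|d\|_\infty<t_0$, and let $d$ minimize $E(\varphi,\cdot)$. Put $h=aJ\kappa(\varphi)|\nabla\varphi|^2$. Then
\begin{equation}\label{deq}
\lambda(\zeta):=\int A\cdot\nabla(\zeta\nu(\varphi))=\int a\nabla d\cdot\nabla\zeta-\int h\zeta
\end{equation}
vanishes for bounded $\zeta$ with $\nabla\zeta\in L^p$ and zero trace. On $W^{1,p}\cap C_c(\overline{\mathcal O})$ it is given by a measure on $\partial\mathcal O$, and for $x\in\partial\mathcal O$,
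\[
|\lambda|(\partial\mathcal O)\lesssim\int|\nabla U|^p,\qquad|\lambda|(B(x,r))\lesssim r^{n-p}\big(\Theta_U(2r)+\Theta_U(2r)^{1/p'}\big).
\]
\end{lemma}

\begin{proof}
The first claim is the Euler--Lagrange equation for $d$. Let $T_k(t)=\max\{-1,\min\{kt,1\}\}$. Let $\xi\ge0$ be either $1$ or a compactly supported Lipschitz function. From $\lambda(\xi T_k(d))=0$ we get
\[
k\int_{\{|d|<1/k\}}\xi a|\nabla d|^2\le\int\xi|h|+\int a|\nabla d||\nabla\xi| .
\]
For $\zeta\in W^{1,p}\cap C_c(\overline{\mathcal O})$ with $|\zeta|\le\xi$, write $\lambda(\zeta)=\lambda(\zeta(1-T_k(|d|)))$. Since $\nabla d=0$ a.e.\ on $\{d=0\}$, the term $\int(1-T_k(|d|))a\nabla d\cdot\nabla\zeta$ tends to zero as $k\to\infty$. Thus
\[
|\lambda(\zeta)|\le2\int\xi|h|+\int a|\nabla d||\nabla\xi| .
\]
Now take $\xi=1$, and then a cutoff for $B(x,r)$.
\end{proof}

Suppose, in addition, that variations of $\varphi$ give $\int A\cdot\nabla(\xi J\tau(\varphi))=\int\xi\,d\sigma$ for a measure $\sigma$. Splitting a smooth compactly supported $\zeta$ along $\tau(\varphi)$ and $\nu(\varphi)$, we obtain
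\begin{equation}\label{force}
\int A\cdot\nabla\zeta=\int\zeta\cdot d\mu,\qquad\mu=\tau(\varphi)\sigma+\nu(\varphi)\lambda .
\end{equation}
If $|\mu|$ is finite and subcritical, this extends by \eqref{adams} to $W^{1,p}(D)$, respectively to $\dot H$.

\begin{proof}[Proof of Proposition~\ref{pr:block}]
\emph{Step 1: construction.} Fix $0\le f\in C_c^\infty(\partial\R^n_+)$ with $\int f=1$. For small $g>0$, let $W=(\psi,d)$ minimize
\[
E(\theta+\psi,d)-s\,g^{p-1}\int\psi f
\]
in $\dot H\cap\mathcal A(\R^n_+)$. A minimizer exists by the direct method. A competitor $(scg\psi_0,0)$ with $\int\psi_0f=1$ shows that the minimum is at most $-cg^p$. Hence, uniformly in $\theta$,
\begin{equation}\label{advance}
\|\nabla W\|_p\lesssim g,\qquad s\int\psi f\ge cg .
\end{equation}
There is a fixed field $\Xi\in L^{p'}$ with $\int\psi f=\int\Xi\cdot\nabla\psi$ on $\dot H$. Choose $\mathcal K$ so that $\Xi$ has small norm outside $\mathcal K$. Then \eqref{advance} gives $\int_{\mathcal K}|\nabla\psi|^p\gtrsim g^p$.

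Lemma~\ref{la:reg}(3) applies with $\omega=g^{p-1}f\,dx'$, $\alpha=\frac12$, and $L\approx g^p$. Together with the Sobolev inequality, it gives $|W|\lesssim g$. So $\|d\|_\infty<t_0$ for small $g$. Now Lemma~\ref{la:kato} and \eqref{force}, with $\sigma=sg^{p-1}f\,dx'$, yield \eqref{b1} and \eqref{b2}.

\emph{Step 2: the total force.} In \eqref{b1} take $\zeta=J\tau(\theta+\psi)-\tau(\theta)$. We have
\[
\nabla\zeta=-(\kappa'd\,\nabla\psi+\kappa\nabla d)\,\tau+J\kappa\,\nu\nabla\psi,\qquad\text{so}\qquad\nabla w\cdot\nabla\zeta=-J\kappa'd\,|\nabla\psi|^2 .
\]
Since $\int\zeta\cdot d\mu=sg^{p-1}-\tau(\theta)\cdot F$, it follows that
\begin{equation}\label{key}
s\,\tau(\theta)\cdot F=g^{p-1}+s\int aJ\kappa'(\theta+\psi)\,d\,|\nabla\psi|^2=g^{p-1}\big(1+O(g^2)\big).
\end{equation}

Because $\Nn$ is not a circle, $\kappa^2$ is periodic and not constant. So for each sign $s$ there is a nondegenerate closed interval $I_s$, taken modulo the period, near which $|\kappa|\ge c$ and $s\kappa'/\kappa\ge c$. Let $\theta\in I_s$ and let $g$ be small. Then $h$ has the sign of $\kappa(\theta)$. Testing \eqref{deq} with the part of $d$ of the opposite sign shows that this part vanishes. So $hd\ge0$. Testing with $d$ gives $\int hd=\int a|\nabla d|^2$.

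Next, test \eqref{deq} with a fixed $0\le\zeta_0\in C_c^\infty(\R^n_+)$ equal to $1$ on $\mathcal K$. This gives
\[
g^p\lesssim\int|h|\zeta_0=\Big|\int a\nabla d\cdot\nabla\zeta_0\Big|\lesssim g^{(p-2)/2}\Big(\int a|\nabla d|^2\Big)^{1/2}.
\]
Hence $\int hd\gtrsim g^{p+2}$. The integral term in \eqref{key} equals $\int(s\kappa'/\kappa)hd$, so
\begin{equation}\label{gain}
s\,\tau(\theta)\cdot F\ge g^{p-1}(1+cg^3)\qquad\text{for }\theta\in I_s .
\end{equation}

\emph{Step 3: the weights.} Choose smooth periodic $\beta_s$ with $s\beta_s'=-1$ outside $I_s$, and put $b_s=1+c_2\eps^2\beta_s$. Then
\[
\bb(\theta+\psi,\mu)(\partial\R^n_+)=g^{p-1}\int b_s(\theta+\psi)f=g^{p-1}\Big(b_s(\theta)+c_2\eps^2\beta_s'(\theta)\int\psi f+O(c_2\eps^2g^2)\Big).
\]
Let $\Delta$ be $b_s(\theta)|\tau(\theta)\cdot F|$ minus this quantity. If $\theta\in I_s$, take $g=\eps$. By \eqref{gain}, $\Delta\ge(c-Cc_2)\eps^2g^p$, and we fix $c_2$ so that $Cc_2\le c/2$. If $\theta\notin I_s$, take $g=\eps^3$. By \eqref{advance} and \eqref{key},
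\[
\Delta\ge g^{p-1}(cc_2\eps^2g-Cg^2)=(cc_2-C\eps)\,\eps^2g^p .
\]
In both cases $\Delta\gtrsim\eps^2g^p$ for small $\eps$. This gives \eqref{b3}.
\end{proof}

\section{Failure of $\epsilon$-regularity: Proof of Theorem~\ref{th:counter}}\label{s:counter}

An \emph{approximate solution} is a pair $(U,\mu)$ with the following properties. The map $U\in\mathcal A(D)$ is continuous on $\overline D$, and $\Theta_U(r)\le Lr^\alpha$ for some $L,\alpha>0$. The $\R^2$-valued measure $\mu$ lives on $\partial D$, $|\mu|$ is subcritical, and
\[
\int_DA\cdot\nabla\zeta=\int\zeta\cdot d\mu\qquad\text{for all }\zeta\in W^{1,p}(D,\R^2).
\]
Our aim is to remove the tangential part $\sigma=\tau(\varphi)\cdot\mu$. With $\eps$ and $b_\pm$ as in Proposition~\ref{pr:block}, put
\[
\mathbf M=\bb(\varphi,\mu)(\partial D),\qquad\mm=c_1\eps^2|\nabla u|^p\,dx+\bb(\varphi,\mu),\qquad\|\mm\|=\sup_{x\in\partial D,\ r>0}r^{p-n}\mm(B(x,r)).
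\]

\begin{proposition}\label{pr:step}
There is $\Lambda$ such that the following holds for all small $\eps$. Let $(U,\mu)$ be an approximate solution with $\|\mm\|\le2\Lambda\eps^{p-1}$, and let $0<t\le\eps^{p-1}$. Then there is an approximate solution $(U',\mu')$ such that:
\begin{enumerate}
\item[(a)] $\|\mm'\|\le\max\{\|\mm\|,\Lambda\eps^{p-1}\}+Ct$.
\item[(b)] $\mathbf M'\le(1-c\eps^5)\mathbf M+Ct$ and $\|u'-u\|_{W^{1,p}}^p\lesssim\mathbf M+t$.
\item[(c)] $\delta|\nabla u'|>c\eps^3$ on a finite subset of $D$ that meets $B(x,t)$ for every $x\in\partial D$.
\end{enumerate}
Moreover, $\nabla u'$ can be taken as close to $\nabla u$ as we wish on any given finite subset of $D$.
\end{proposition}

\begin{proof}
Let $H$ be the surface measure of $\partial D$. Let $\alpha\le\alpha_1$ be an exponent that is admissible for $U$, $|\mu|$, and $H$. Given $\eta>0$, fix blocks for both signs and for an $\eta$-dense set of values $\theta$ which is finite modulo the period. Choose $R$ so large that $\mathcal K\subset B(0,R)$ and that, for each of these blocks, $\{|y|>R\}$ carries at most $\eta$ of the variation of its measure and of $\int|\nabla W|^p+|W|^p|y|^{-p}$. The last integral is finite by Hardy's inequality.

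The construction also depends on a small length $\ell$. Constants $C_*$ may depend on $(U,\mu)$, $\eps$, and $t$, but not on $\eta$, $R$, or $\ell$. We write $o(1)$ for quantities that tend to zero when first $\ell\to0$ and then $\eta\to0$, uniformly in the index $i$ below.

\emph{Step 1: inserting blocks.} Partition $\partial D$ into the Voronoi cells $S$ of a maximal $20\ell$-separated set. To each cell assign two indices $i$, one with $\sigma_i=(\sigma+tH)|_S$ and one with $\sigma_i=-tH|_S$. Then
\[
\sum\sigma_i=\sigma,\qquad\sum|\sigma_i|\le|\sigma|+2tH .
\]
Choose $x_i\in\partial D$ so that the balls $B(x_i,2\ell)$ are disjoint and $\sigma_i$ is carried by $B(x_i,C\ell)$.

Let $m_i=\sigma_i(\partial D)$, and let $s_i$ be its sign, with $s_i=+$ if $m_i=0$. Pick one of the fixed blocks with sign $s_i$ and $|\theta_i-\varphi(x_i)|\le\eta$, and denote its data by $g_i$, $W_i$, $w_i$, $F_i$. Define $v_i\in\R^2$ and $\rho_i\ge0$ by
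\[
v_i=\frac{F_i}{\tau(\theta_i)\cdot F_i},\qquad\rho_i^{n-p}F_i=m_iv_i .
\]
Then $|v_i|\lesssim1$ and $\rho_i^{n-p}g_i^{p-1}\approx|m_i|\le C_*\ell^{n-p+\alpha}$. Therefore $\sum\rho_i^{n-p}\le C_*$ and $R\rho_i/\ell=o(1)$. No block is inserted if $m_i=0$.

On $D_i=\Psi_{x_i}(B^+(0,2R\rho_i))$ we use the coordinate $y=\Psi_{x_i}^{-1}(x)/\rho_i$, and regard $W_i$ and $w_i$ as functions of $x$. Let $\mu_i$ be $\rho_i^{n-p}$ times the measure of the block, restricted to $\{|y|\le R\}$ and pushed forward to $\partial D$. Let $\chi\in C_c^\infty(B(0,2))$ be a cutoff equal to $1$ on $B(0,1)$. Put
\[
\tilde U=U+\sum\chi(y/R)W_i,\qquad\mu^0=\mu-\sum v_i\sigma_i,\qquad\tilde\mu=\mu^0+\sum\mu_i .
\]
On $D_i$ we have $U=(\theta_i,0)+o(1)$, so $\tilde U\in\mathcal A(D)$. Also $\int_{\bigcup D_i}|\nabla U|^p=o(1)$. By the choice of $R$, it follows that $\nabla\tilde u=\nabla u+\sum\mathbf 1_{D_i}\nabla w_i+o(1)$ in $L^p$, and
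\begin{equation}\label{glue}
\begin{aligned}
\tilde A&=A+\sum\mathbf 1_{D_i}|\nabla w_i|^{p-2}\nabla w_i+o(1)&&\text{in }L^{p'},\\
|\nabla\tilde u|^p&=|\nabla u|^p+\sum\mathbf 1_{D_i}|\nabla w_i|^p+o(1)&&\text{in }L^1 .
\end{aligned}
\end{equation}

\emph{Step 2: the error in the equation.} Let $\zeta\in W^{1,p}(D,\R^2)$, and let $\zeta_i$ be its mean on $B_i=B(x_i,\ell)\cap D$. Multiply $\zeta-\zeta_i$ by a cutoff for $B(x_i,\ell/2)$ supported in $B(x_i,\ell)$. In the coordinate $y$ this gives an element of $\dot H$ whose gradient has $L^p$-norm $\lesssim\rho_i^{1-n/p}\|\nabla\zeta\|_{L^p(B_i)}$. We apply \eqref{adams} and \eqref{b1} to it. The chart distortion and the contribution of $\{|y|>R\}$ are $o(1)$, so
\begin{align}
\int|\zeta-\zeta_i|\,d|\mu_i|&\lesssim|m_i|^{1/p'}\|\nabla\zeta\|_{L^p(B_i)},\label{e1}\\
\int_{D_i}|\nabla w_i|^{p-2}\nabla w_i\cdot\nabla\zeta&=\int(\zeta-\zeta_i)\cdot d\mu_i+o(1)|m_i|^{1/p'}\|\nabla\zeta\|_{L^p(B_i)} .\label{e2}
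\end{align}
By \eqref{adams2},
\begin{equation}\label{e3}
\int|\zeta-\zeta_i|\,d|\sigma_i|\le C_*\ell^{\alpha/p}|\sigma_i|(\partial D)^{1/p'}\|\nabla\zeta\|_{L^p(B(x_i,C\ell)\cap D)},
\end{equation}
and these balls have bounded overlap. Moreover,
\[
\mu_i(\partial D)=m_iv_i+o(1)|m_i|,\qquad|\mu_i|(\partial D)\lesssim|m_i|,\qquad|\zeta_i||m_i|\le\int\big(|\zeta|+|\zeta-\zeta_i|\big)\,d|\sigma_i| .
\]
Summing with H\"older's inequality, we get from \eqref{glue} and \eqref{e2} that
\[
\int\tilde A\cdot\nabla\zeta-\int\zeta\cdot d\tilde\mu=\sum v_i\cdot\int(\zeta-\zeta_i)\,d\sigma_i+o(1)\|\zeta\|_{W^{1,p}} .
\]
Put $\omega=|\tilde\mu|+H$. By \eqref{e1} and \eqref{e3}, we conclude that
\begin{equation}\label{error}
\Big|\int\tilde A\cdot\nabla\zeta-\int\zeta\cdot d\tilde\mu\Big|\le o(1)\|\zeta\|_{W^{1,p}},\qquad\int|\zeta|\,d\omega\le C_*\|\zeta\|_{W^{1,p}} .
\end{equation}

We also claim that, for $x\in\partial D$ and $r\le r_0$,
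\begin{equation}\label{omega}
r^{p-n}\omega(B(x,r))\le C\eps^{p-1}+C_*r^\alpha,\qquad N_\omega(r)\le C\eps^p+C_*r^\alpha .
\end{equation}
The measure $|\mu^0|+H\lesssim|\mu|+H$ contributes at most $C_*r^\alpha$ to each. If $r\ge\ell$, the indices with $|x_i-x|\le2r$ satisfy $\sum|\sigma_i|(\partial D)\le C_*r^{n-p+\alpha}$. Summing \eqref{e1} and \eqref{e3} over them shows that the $\mu_i$ also contribute at most $C_*r^\alpha$. If $r<\ell$, at most one $\mu_i$ charges $B(x,r)$. By \eqref{b2} and \eqref{adams}, it satisfies
\[
|\mu_i|(B(x,r))\lesssim\eps^{p-1}\min\{r,\rho_i\}^{n-p},\qquad\int|\zeta|\,d|\mu_i|\lesssim\eps^{p-1}\min\{r,\rho_i\}^{(n-p)/p'}\|\nabla\zeta\|_p
\]
for $\zeta$ vanishing outside $B(x,r)$. This proves \eqref{omega}.

\emph{Step 3: correction.} Let $U'$ minimize
\[
E(U')-\int u'\cdot d\tilde\mu+\frac12\int|u'-\tilde u|^2\,dH
\]
in $\mathcal A(D)$. The direct method applies, since $u'$ is bounded and $\varphi'$ may be shifted by periods. Uniform convexity gives
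\[
E(U')-E(\tilde U)\ge\int\tilde A\cdot\nabla(u'-\tilde u)+c\|\nabla(u'-\tilde u)\|_p^p .
\]
So comparison with $\tilde U$ and \eqref{error} yield
\[
c\|\nabla(u'-\tilde u)\|_p^p+\frac12\int|u'-\tilde u|^2\,dH\le o(1)\|u'-\tilde u\|_{W^{1,p}} .
\]
Hence
\begin{equation}\label{close}
\|u'-\tilde u\|_{W^{1,p}}+\int|u'-\tilde u|\,d\omega=o(1).
\end{equation}
Variations of $\varphi'$ produce the tangential force
\[
\sigma'=\tau(\varphi')\cdot\big(\tilde\mu-(u'-\tilde u)H\big),\qquad|\sigma'|\lesssim\omega .
\]
The quantities $\mathbf M'$ and $\mm'$ depend only on $U'$ and $\sigma'$, so they are already defined.

\emph{Step 4: the new force.} The functions $b_\pm(\varphi)$ and $\tau(\varphi)$ are Lipschitz functions of $\gamma(\varphi)$. By \eqref{close} and subadditivity, the boundary part of $\mm'$ is at most $\bb(\tilde\varphi,\mu^0)+\sum\bb(\tilde\varphi,\mu_i)$ plus a measure of mass $o(1)$.

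The measure $\bb(\tilde\varphi,\mu^0)$ has mass $o(1)$. Indeed, $\tau(\varphi)\cdot\mu^0=\sum(1-\tau(\varphi)\cdot v_i)\sigma_i$ has variation $o(1)$, because $\tau(\theta_i)\cdot v_i=1$. Also $\tilde\varphi=\varphi$ outside a set of $|\mu^0|$-measure at most $C_*\sum(R\rho_i)^{n-p+\alpha}=o(1)$.

Let $\mathfrak n_i=b_+(\varphi)\sigma_i^++b_-(\varphi)\sigma_i^-$, so that $\sum\mathfrak n_i\le\bb(\varphi,\mu)+4tH$. By \eqref{b3},
\begin{equation}\label{budget}
\begin{aligned}
\bb(\tilde\varphi,\mu_i)(\partial D)+2c_1\eps^2\int_{D_i}|\nabla w_i|^p&\le\big(b_{s_i}(\theta_i)+o(1)\big)|m_i|\\
&\le\mathfrak n_i(\partial D)+o(1)|\sigma_i|(\partial D).
\end{aligned}
\end{equation}
Since $\int_{D_i}|\nabla w_i|^p\approx g_i|m_i|$ and $\eps^3\le g_i\le1$, summation gives both parts of (b). From \eqref{glue}, \eqref{close}, and \eqref{budget} we also get, uniformly in $x$ and $r$,
\begin{equation}\label{large}
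\mm'(B(x,r))\le(\mm+4tH)(B(x,r+C\ell))+o(1).
\end{equation}

\emph{Step 5: small scales.} Lemma~\ref{la:reg} applies to $U'$ with the measure $C\omega$. For each fixed $r_1\le r_0$, \eqref{glue} and \eqref{close} give $\Theta_{U'}(r_1)\le C_*r_1^\alpha+o(1)$. Fix $r_1$ so that $C_*r_1^\alpha\le\eps^p$, both here and in \eqref{omega}. Lemma~\ref{la:reg}(1) then gives $\Theta_{U'}(r)\lesssim\eps^p$ for $r\le r_1$. Since $|\sigma'|\lesssim\omega$, we obtain
\[
\mm'(B(x,r))\le\Lambda\eps^{p-1}r^{n-p}\qquad\text{for }r\le r_1,
\]
with $\Lambda$ depending only on $p$, $D$, $\Nn$. For $r\ge r_1$ we use \eqref{large}. This proves (a).

By (a) and the definition of $\mm'$,
\[
\sup_{r>0}\Theta_{U'}(r)\lesssim\eps^{p-3}.
\]
Here we use $p>3$: for small $\eps$, Lemma~\ref{la:reg}(2) gives $\|d'\|_\infty<t_0$. For fixed $\eta$ and $\ell$ the measure $\omega$ is subcritical. So Lemma~\ref{la:reg}(3), Lemma~\ref{la:kato}, and \eqref{force} show that $(U',\mu')$, with $\mu'=\tau(\varphi')\sigma'+\nu(\varphi')\lambda'$, is an approximate solution.

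\emph{Step 6: oscillation.} For every $x\in\partial D$, the indices with $\sigma_i=-tH|_S$ and $|x_i-x|<t/2$ satisfy $\sum\rho_i^{n-p}\ge1/C_*$. On the other hand, $\sum_i\int_{D_i}|\nabla u'-\nabla w_i|^p=o(1)$. By \eqref{b2}, for one of these indices the copy of $\mathcal K$ in $D_i$ carries an energy of $u'$ of at least $c\rho_i^{n-p}\eps^{3p}$. This copy has volume $\approx\rho_i^n$, and $\delta\approx\rho_i$ on it. So it contains a point where $\delta|\nabla u'|>c\eps^3$, which proves (c).

Finally, $\tilde u=u$ away from $\partial D$. By \eqref{close} and \eqref{int}, $\nabla u'-\nabla u=o(1)$ locally uniformly in $D$. It remains to choose first $\eta$ and then $\ell$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:counter}]
Start from $U_0=0$ and $\mu_0=0$. Apply Proposition~\ref{pr:step} repeatedly, with $t_j=c\,2^{-j}\eps^{p-1}$ and $c$ small. By (a), $\|\mm_j\|\le2\Lambda\eps^{p-1}$ for all $j$, so the iteration never stops. At each step we keep the strict inequality in (c) at the finitely many points produced before. By (b), $\mathbf M_j$ decays geometrically, and $u_j$ converges in $W^{1,p}(D)$ to a bounded map $u$ with trace in $\Nn$. The limit is $p$-harmonic in $D$, and by \eqref{int} the convergence also holds in $C^1_{loc}(D)$.

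Let $T\in C_c^\infty(\R^2,\R^2)$ extend the unit tangent field of $\Nn$. For $\xi\in C^\infty(\overline D)$,
\[
\Big|\int A_j\cdot\nabla(\xi T(u_j))\Big|=\Big|\int\xi\,d\sigma_j\Big|\le2\|\xi\|_\infty\mathbf M_j\to0 .
\]
By strong convergence, $\int A\cdot\nabla(\xi T(u))=0$. By approximation, this holds for all $\xi\in W^{1,p}\cap L^\infty$. If $\zeta\in W^{1,p}\cap L^\infty$ has tangential trace, then $\zeta-(\zeta\cdot T(u))T(u)\in W_0^{1,p}$, so \eqref{eq} holds for $\zeta$. For unbounded $\zeta$ we use $\zeta\min\{1,k/|\zeta|\}$ and let $k\to\infty$. Thus $u$ is $p$-harmonic with free boundary on $\Nn$.

The normalized energy of $u$ is $\lesssim\eps^{p-3}$ on balls centered on $\partial D$. As in Section~\ref{s:partial}, the same bound follows on all balls. It is less than $\epsilon$ if $\eps$ is small.

Every $x\in\partial D$ is a limit of points where $\delta|\nabla u|\ge c\eps^3$. If $u$ had a limit at $x$, then Caccioppoli's inequality and \eqref{int} would force $\delta|\nabla u|\to0$ at $x$. Hence $u$ has no limit at $x$.
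\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is Theorem~\ref{th:main} together with Theorem~\ref{th:counter}. In part (2), round spheres are covered by \cite{MRS}, and the other curves by Theorem~\ref{th:counter}. An ellipsoid that is not round has two principal axes of different lengths. Their plane cuts it in an ellipse that is not a circle, and along this ellipse the normal of the ellipsoid lies in the plane. So the map that Theorem~\ref{th:counter} provides for the ellipse also solves \eqref{eq} for the ellipsoid.
\end{proof}

\end{document}
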